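\documentclass[reqno,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{rem}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\ep}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Chaos for the Navier--Stokes--Fourier system]{Chaotic solutions for the Navier--Stokes--Fourier system driven by a steady wall temperature}
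\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider a viscous and heat conducting ideal gas in a closed rigid container, with no external force and a time-independent wall temperature. We construct a smooth container and wall temperatures uniformly close to a constant for which, at high pressure, the Navier--Stokes--Fourier system has a compact invariant set of classical solutions with positive topological entropy. This set lies on a four-dimensional invariant manifold, on which two resonant sound waves oscillate rapidly while their amplitudes evolve slowly.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The model}
This paper concerns the long time behavior of the system
\begin{equation}\label{NSF}
\left\{\begin{aligned}
\partial_t\rho+\nabla\cdot(\rho u)&=0,\\
\rho(\partial_tu+u\cdot\nabla u)+\nabla(\rho\theta)&=\nabla\cdot\mathbb S,\\
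c_v\rho(\partial_t\theta+u\cdot\nabla\theta)+\rho\theta\,\nabla\cdot u&=\kappa\Delta\theta+\mathbb S:\nabla u,
\end{aligned}\right.
\end{equation}
in a smooth bounded domain $\Omega\subset\R^d$, $d\in\{2,3\}$, with boundary conditions
\begin{equation}\label{BC}
u=0,\qquad \theta=\theta_B\qquad\text{on }\partial\Omega .
\end{equation}
Here $\rho$, $u$ and $\theta$ are the density, velocity and temperature of an ideal gas, and
\[
\mathbb S=\mu\Big(\nabla u+\nabla u^T-\frac2d(\nabla\cdot u)\,\mathrm{Id}\Big)+\mu_b(\nabla\cdot u)\,\mathrm{Id}.
\]
The constants $c_v,\mu,\kappa>0$ and $\mu_b\geq0$ are arbitrary, and are fixed throughout. We write $\nabla\cdot\mathbb S=\cL u=\mu\Delta u+\mu'\nabla\nabla\cdot u$, where $\mu'\geq0$, and we set $c_p=c_v+1$, $\gamma=c_p/c_v$ and $s=(\mu c_p/\kappa)^{1/2}$.

The wall temperature $\theta_B>0$ is smooth and does not depend on time. If $\Theta$ is its harmonic extension, then for each $\ep>0$
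\begin{equation}\label{rest}
(\rho,u,\theta)=\big(\ep^{-2}/\Theta,\,0,\,\Theta\big)
\end{equation}
is a state of rest with pressure $\ep^{-2}$. No mechanical work is done on the gas and there is no buoyancy. The question we study is whether such a gas has to come to rest and, if not, how complicated its motion can be.

\subsubsection{Convergence to rest}
For the incompressible version of \eqref{NSF}, Dostal\'ik, Pr\r{u}\v{s}a and Rajagopal \cite{DPR} proved that classical solutions converge to the state of rest, whatever the wall temperature. The compressible case is harder (see the discussion in \cite{Prusa}). The convergence results we know of require $\theta_B$ to be close to a constant in a smooth norm. We refer to \cite{MN,VZ} for small strong solutions, and to Feireisl, Lu and Sun \cite{FLS} for arbitrary weak solutions, under the constitutive assumptions of the weak theory. For general data that theory provides a trajectory attractor \cite{FS}. Temperature-driven turbulence is studied in this framework in \cite{FLSY}, but the existence of an attractor does not tell whether the dynamics on it is trivial.

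\subsubsection{Oscillations and chaos}
It is classical in physics that a temperature gradient along a wall can excite sound. The linear theory for tubes goes back to Kramers \cite{Kramers} and Rott \cite{Rott}, see also \cite{Swift,SY}, and relies on formal approximations. Chaotic oscillations of thermally driven gas columns were observed by Yazaki, Takashima and Mizutani \cite{YTM}.

On the mathematical side, Hopf bifurcation of viscous shocks was proved under spectral hypotheses in \cite{TZ}, and was detected numerically for an inflow-outflow problem in \cite{BMZ}. Vakulenko \cite{Vak} constructed strange attractors for a Boussinesq model with gravity and spatially varying sources. To our knowledge, no proof of chaotic behavior has been given for \eqref{NSF}--\eqref{BC}. The purpose of this paper is to give one, with no spectral hypothesis and no numerical step. There are two difficulties. The only data at our disposal are the shape and the temperature of the wall. Moreover, the continuity equation loses a derivative, so the usual invariant manifold theorems for parabolic equations do not apply.

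\subsection{Slow-fast viewpoint and acoustic modes}\label{sec:slowfast}
We use the unknown $U=(q,u,\vt)$, where
\[
\rho=\ep^{-2}e^q/\Theta,\qquad\theta=\Theta e^{\vt},\qquad\text{and we set}\qquad p=q+\vt,\qquad b=\nabla\log\Theta .
\]
Let $\langle f\rangle=\int_\Omega f\Theta^{-1}/\int_\Omega\Theta^{-1}$ and $\mathfrak m(q)=\log\langle e^q\rangle$. We study
\begin{equation}\label{sys}
\left\{\begin{aligned}
(\partial_t+u\cdot\nabla)q&=-\nabla\cdot u+b\cdot u-\mathfrak m(q),\\
(\partial_t+u\cdot\nabla)u&=-\Theta e^\vt\nabla p+\ep^2\Theta e^{-q}\cL u,\\
(\partial_t+u\cdot\nabla)\vt&=-b\cdot u-(\gamma-1)\nabla\cdot u+(\gamma-1)\ep^2e^{-p}\big(\kappa\Delta(\Theta e^\vt)+\mathbb S:\nabla u\big),
\end{aligned}\right.
\end{equation}
with $u=0$ and $\vt=0$ on $\partial\Omega$. Without the term $\mathfrak m(q)$ this is exactly \eqref{NSF}--\eqref{BC}. This term removes the neutral direction due to the conservation of mass. Solutions of \eqref{sys} satisfy $\frac{d}{dt}\mathfrak m(q)=-\mathfrak m(q)$. Hence \emph{a solution of \eqref{sys} that is bounded for $t\in\R$ has $\mathfrak m(q)=0$}: it solves \eqref{NSF}--\eqref{BC} and has the same mass as \eqref{rest}.

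We write \eqref{sys} as $\partial_tU=L_\ep U+\cN_\ep(U)$, where
\begin{equation}\label{L}
L_\ep U=\begin{pmatrix}-\nabla\cdot u+b\cdot u-\langle q\rangle\\ -\Theta\nabla p+\ep^2\Theta\cL u\\ -b\cdot u-(\gamma-1)\nabla\cdot u+(\gamma-1)\ep^2\kappa\Delta(\Theta\vt)\end{pmatrix}.
\end{equation}
We denote by $\cQ_\ep$ the symmetric bilinear map such that $\cQ_\ep(U,U)$ is the quadratic part of $\cN_\ep(U)$.

For $\ep=0$ the linearized equations describe sound waves. We call $\omega>0$ an \emph{acoustic frequency}, with real mode $\phi$, if
\begin{equation}\label{acoustic}
-\gamma\nabla\cdot(\Theta\nabla\phi)=\omega^2\phi\ \text{ in }\Omega,\qquad\partial_n\phi=0\ \text{ on }\partial\Omega,\qquad\int_\Omega\phi^2=1 .
\end{equation}
For a simple frequency $\omega_j$, the operator $L_0$, with boundary condition $u\cdot n=0$, has the eigenvalue $i\omega_j$. An eigenvector $e_j^0$ and the dual linear form $\ell_j^0$ are given by
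\begin{equation}\label{e0}
\begin{gathered}
e^0_j:\qquad p=\phi_j,\qquad u=\frac{i\Theta\nabla\phi_j}{\omega_j},\qquad\vt=\frac{\phi_j}{c_p}-\frac{\nabla\phi_j\cdot\nabla\Theta}{\omega_j^2},\\
\ell^0_j(U)=\frac12\int_\Omega\Big(p\phi_j-\frac{i\gamma}{\omega_j}u\cdot\nabla\phi_j\Big).
\end{gathered}
\end{equation}
For small $\ep$ the phase of such a wave is a fast variable and its amplitude is a slow one. We will see that the boundary layer damps the wave at a rate proportional to $\ep D_j$, where
\begin{equation}\label{D}
D_j=\int_{\partial\Omega}\Theta^{1/2}\Big(\gamma\Theta|\nabla\phi_j|^2+\frac{\gamma-1}{s}\,\omega_j^2\phi_j^2-\frac{\gamma}{s(1+s)}\,\phi_j\nabla\phi_j\cdot\nabla\Theta\Big).
\end{equation}
This is the analogue, for a general domain, of the formula of Kramers and Rott. Its last term has no sign.

We will arrange that $\omega_2\approx2\omega_1$, that $D_1$ and $D_2$ nearly vanish, and that all other modes are damped. After rescaling, the amplitudes of the first two modes then approximately obey
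\begin{equation}\label{model}
A_1'=(-1-ia^2)A_1+A_2\bar A_1,\qquad A_2'=aA_2-A_1^2,
\end{equation}
for a small $a>0$. This system was introduced by Vyshkind and Rabinovich \cite{VR} and studied numerically in \cite{WFO}. The second mode grows slowly and, from time to time, gives its energy to the first one in a short burst.

\subsection{Function spaces}\label{sec:spaces}
We write $\|\cdot\|$ for the norm of $L^2(\Omega)$, and $z(x)=\operatorname{dist}(x,\partial\Omega)$. For integers $k\geq-1$ let
\[
\mathbf V^k=H^{k+1}\times(H^{k+2}\cap H^1_0)^{d+1},\qquad\mathbf H^k=H^{k+1}\times(H^k)^{d+1}.
\]
For $\ep>0$ and $\lambda\notin(-\infty,0)$, the operator $\lambda-L_\ep:\mathbf V^k\to\mathbf H^k$ is Fredholm of index zero. Indeed, up to compact terms, it splits into a Dirichlet Laplacian for $\vt$ and a system for $(q,u)$. For $\lambda=0$ the latter is the Stokes system with prescribed divergence \cite[Chapter IV]{Galdi}. For $\lambda\neq0$, elimination of $q$ leaves the operator
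\begin{equation}\label{lame}
\ep^2\mu\Delta+(\ep^2\mu'+\lambda^{-1})\nabla\nabla\cdot\ ,
\end{equation}
which is strongly elliptic after multiplication by $\lambda^{1/2}$. Moreover $\lambda-L_\ep$ is injective for large $\lambda>0$. So the spectrum of $L_\ep$ outside $(-\infty,0)$ consists of isolated eigenvalues of finite multiplicity, with smooth generalized eigenvectors.

For functions on $\R\times\Omega$, or on $\R$, and for $\sigma\geq0$, we use the norms
\[
\|f\|_{\cH^k_\sigma}=\sup_{t_0\in\R}e^{-\sigma|t_0|}\|f\|_{H^k((t_0,t_0+1)\times\Omega)} .
\]
For $k\geq3$ we have $\|fg\|_{\cH^k_\sigma}\leq C\|f\|_{\cH^k_0}\|g\|_{\cH^k_\sigma}$. We set, with the natural norms,
\begin{gather*}
\cW^k_\sigma=\{f:\ f,\nabla f\in\cH^k_\sigma\},\qquad
\cU^k_\sigma=\{f:\ f,\partial_tf,\nabla f,\nabla^2f\in\cH^k_\sigma,\ f|_{\partial\Omega}=0\},\\
\mathbf X^k_\sigma=\cW^k_\sigma\times(\cU^k_\sigma)^{d+1},\qquad
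\mathbf Y^k_\sigma=\cW^k_\sigma\times(\cH^k_\sigma)^{d+1}.
\end{gather*}

\subsection{Main result}
Recall that the golden mean shift is the shift on the set of sequences in $\{0,1\}^{\mathbb Z}$ without two consecutive zeros. Its topological entropy is $\log\frac{1+\sqrt5}2$.

\begin{theorem}\label{th:main}
There is a rectangular box $Q\subset\R^d$ with the following property. For every $\eta>0$ there exist a smooth star-shaped domain $\Omega$, at Hausdorff distance at most $\eta$ from $Q$, and $\ep_0>0$, such that for every $\ep\in(0,\ep_0)$ one can find a smooth wall temperature with $\sup|\theta_B-1|\leq\eta$ and a compact set $\cK\subset C^2(\bar\Omega)^{d+2}$ satisfying the following.
\begin{enumerate}
\item Through each point of $\cK$ passes a classical solution of \eqref{NSF}--\eqref{BC}, defined for all $t\in\R$ and contained in $\cK$. It has positive density and temperature, and the same mass as \eqref{rest}. These solutions define a continuous flow on $\cK$ without rest points.
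\item This flow has a compact global cross-section, and the return map has the golden mean shift as a topological factor. In particular, the flow has positive topological entropy.
\end{enumerate}
\end{theorem}

\begin{rem}
The container is a box with rounded edges and one finely corrugated face. The wall temperature is the trace of the explicit function \eqref{Theta}, and its gradient is not small. The symbols $0$ and $1$ record whether a burst of the fundamental mode is weak or strong. We do not claim that $\cK$ is an attractor.
\end{rem}

\subsection{A four-dimensional slow manifold}
The theorem rests on four propositions. The first one locates the unstable spectrum uniformly in $\ep$. Given two balls $\mathbb B_0\subset\mathbb B_1$, we call a smooth domain \emph{admissible} if it lies between them and is star-shaped with respect to every point of $\mathbb B_0$.

\begin{proposition}\label{prop:loc}
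There are $c_0,C_0>0$, depending only on the two balls and on the gas, with the following property. Let $\Omega$ be admissible, let $K\geq1$ and $0<\ep\leq1$, and assume
\begin{equation}\label{small}
\|\Theta-1\|_{L^\infty}\leq c_0,\qquad\|b\|_{L^\infty}\leq K,\qquad K\|b\|_{L^3}\leq c_0 .
\end{equation}
Then every eigenvalue of $L_\ep$ with $\Re\lambda\geq0$ satisfies $c_0\leq|\lambda|\leq C_0K$.
\end{proposition}

In the remaining region the eigenvalues come from sound waves. By a \emph{family} we mean a map $\beta\mapsto\Theta_\beta$, affine on a compact box $\cP\subset\R^3$, whose values are positive harmonic functions that are smooth on $\bar\Omega$.

\begin{proposition}\label{prop:ac}
Fix $\Omega$, a family and $0<c_0<R$. Assume that for all $\beta\in\cP$ the acoustic frequencies in $(0,R]$ are simple, say $\omega_1<\dots<\omega_N<R$, with $N\geq2$. Then for small $\ep$ the operator $L_\ep$ has algebraically simple eigenvalues, continuous in $\beta$,
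\begin{equation}\label{expansion}
\lambda_j=i\omega_j-\ep\,\frac{(1+i)\sqrt\mu}{(2\omega_j)^{3/2}}\,D_j+O(\ep^2),\qquad1\leq j\leq N .
\end{equation}
Apart from these and their conjugates, it has no eigenvalue with $\Re\lambda\geq0$ and $c_0\leq|\lambda|\leq R$. The spectral projections can be written $\ell^\ep_j(\cdot)e_j^\ep$, in such a way that
\begin{equation}\label{cj}
c_1^\ep=2\ell_1^\ep\big(\cQ_\ep(e_2^\ep,\bar e_1^\ep)\big),\qquad c_2^\ep=\ell_2^\ep\big(\cQ_\ep(e_1^\ep,e_1^\ep)\big)
\end{equation}
converge as $\ep\to0$ to the numbers $c_1^0,c_2^0$ obtained from \eqref{e0}. All this is uniform in $\beta$.
\end{proposition}

The third proposition provides the container.

\begin{proposition}\label{prop:box}
There is a box $Q$ such that for every $\eta>0$ there exist a smooth star-shaped domain $\Omega$ at distance at most $\eta$ from $Q$, numbers $0<c_0<R$, and a family with $\cP=[0,2]^2\times[-\eta_1,\eta_1]$ and $\|\Theta_\beta-1\|_{L^\infty}\leq\eta$, for which the following holds on $\cP$.
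\begin{enumerate}
\item For $\ep\leq1$, the eigenvalues of $L_\ep$ with $\Re\lambda\geq0$ satisfy $c_0\leq|\lambda|\leq R$.
\item The assumption of Proposition~\ref{prop:ac} holds, and $D_j>0$ for $3\leq j\leq N$.
\item For $j=1,2$ we have $|\omega_j-j\sqrt\gamma|\leq\eta$. Moreover $D_j>0$ if $\beta_j=0$, $D_j<0$ if $\beta_j=2$, and $\omega_2-2\omega_1$ has the sign of $\beta_3$ if $\beta_3=\pm\eta_1$.
\item $\big|c_1^0c_2^0+(\gamma+1)^2/(8\gamma|Q|)\big|\leq\eta$.
\end{enumerate}
\end{proposition}

The last one shows that the space spanned by two nearly neutral modes, which is only approximately invariant, is close to a true invariant manifold. Here $\ep$ is fixed and we drop it from the notation. For $Z\in\C^2$ we write $EZ=2\Re(Z_1e_1+Z_2e_2)$.

\begin{proposition}\label{prop:cm}
Fix $\Omega$, $\ep$ and a family. Assume that $L$ has four distinct simple eigenvalues $\lambda_1,\lambda_2,\bar\lambda_1,\bar\lambda_2$, continuous in $\beta$ and with real parts less than $1/2$, and no other eigenvalue with $\Re\lambda\geq0$. Then there are $\sigma,r_0,C>0$ such that, if $r\leq r_0$ and $|\Re\lambda_j|\leq\sigma/2$ for $j=1,2$, there are Lipschitz maps
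\[
\Psi:\{|Z|\leq r\}\to C^2(\bar\Omega)^{d+2},\qquad\Gamma:\{|Z|\leq r\}\to\C^2
\]
with $\ell_j(\Psi(Z))=0$ and $|\Gamma_j(Z)-\ell_j(\cQ(EZ,EZ))|\leq Cr^3$, and with the following property. If
\begin{equation}\label{reduced}
\dot Z_j=\lambda_jZ_j+\Gamma_j(Z),\qquad j=1,2,
\end{equation}
and $|Z(t)|\leq r$ for all $t\in\R$, then $U=EZ+\Psi(Z)$ is a classical solution of \eqref{sys}.
\end{proposition}

\subsection{Structure of the paper}
Propositions~\ref{prop:loc}, \ref{prop:ac}, \ref{prop:box} and \ref{prop:cm} are proved in Sections~\ref{sec:loc}, \ref{sec:ac}, \ref{sec:box} and \ref{sec:cm}. They are combined in Section~\ref{sec:main} to give Theorem~\ref{th:main}. Appendix~\ref{app} constructs a horseshoe for \eqref{model} that survives small perturbations.

\section{Proof of Proposition~\ref{prop:loc}}\label{sec:loc}

Admissible domains are uniformly Lipschitz. So the inequalities
\[
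\|f/z\|+\|f\|_{L^6}\leq C\|\nabla f\|\quad(f\in H^1_0),\qquad\|\psi\|_{L^2(z<h)}\leq Ch^{1/2}\|\psi\|_{H^1}
\]
hold with uniform constants. We also use the Bogovskii operator $\mathfrak B$ associated with $\mathbb B_0$. For $g\in L^2(\Omega)$ with zero mean it satisfies $\mathfrak Bg\in H^1_0(\Omega)^d$ and $\nabla\cdot\mathfrak Bg=g$. It is a pseudodifferential operator of order $-1$ on $\R^d$ that depends only on $\mathbb B_0$, see \cite{CM}. Hence, uniformly in $\Omega$,
\begin{equation}\label{bog}
\|\nabla\mathfrak Bg\|\leq C\|g\|,\qquad\|\mathfrak Bg\|\leq C\|g\|_{(H^1)'} .
\end{equation}

Let $L_\ep U=\lambda U$ with $\Re\lambda\geq0$. Since $\nabla\cdot u-b\cdot u=\Theta\nabla\cdot(u/\Theta)$, the first equation gives $(\lambda+1)\langle q\rangle=0$, so $\langle q\rangle=0$. With $T=\Theta\vt$ and $\kappa_\ep=\ep^2\kappa/c_p$ the equations become
\begin{equation}\label{eig}
\frac{\lambda p}\gamma+\nabla\cdot u=\kappa_\ep\Delta T,\qquad
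\frac{\lambda u}\Theta+\nabla p=\ep^2\cL u,\qquad
\frac{\lambda T}\Theta+b\cdot u-\frac{\lambda p}{c_p}=\kappa_\ep\Delta T .
\end{equation}

\medskip\noindent
{\bf Step 1:} large eigenvalues. We test the three components of $L_\ep U=\lambda U$ with $\bar q$, $\bar u/\Theta$ and $c_v\bar\vt$. Since $\Theta$ is harmonic, $\Re\int\nabla(\Theta\vt)\cdot\nabla\bar\vt=\int\Theta|\nabla\vt|^2$. We obtain
\begin{multline}\label{energy}
\Re\lambda\int\Big(|q|^2+\frac{|u|^2}\Theta+c_v|\vt|^2\Big)+\ep^2\int\big(\mu|\nabla u|^2+\mu'|\nabla\cdot u|^2+\kappa\Theta|\nabla\vt|^2\big)\\
=-\Re\int(c_v\vt-q)\,b\cdot\bar u .
\end{multline}
The last equation in \eqref{eig} reads $\lambda(c_v\vt-q)=\ep^2\kappa\Delta T-c_p\,b\cdot u$. So the right-hand side of \eqref{energy} is at most
\[
c_pK^2\frac{\Re\lambda}{|\lambda|^2}\|u\|^2+\frac{\ep^2\kappa}{|\lambda|}\|\nabla T\|\,\|\nabla(b\cdot u)\| .
\]
Interior estimates for the harmonic function $\nabla\Theta$ give $|\nabla b|\leq CK/z+K|b|$. By \eqref{small} it follows that $\|\nabla(b\cdot u)\|\leq CK\|\nabla u\|$ and $\|\nabla T\|\leq C\|\nabla\vt\|$. If $|\lambda|>C_0K$ with $C_0$ large, the right-hand side is absorbed. Then $u=0$ and $\vt=0$, and hence $U=0$.

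\medskip\noindent
{\bf Step 2:} small eigenvalues. Assume $|\lambda|\leq c_0$. Let $h=\ep(|\lambda|+\ep^2)^{-1/2}\in(0,1]$, and set
\[
\|f\|_h=h^{-1}\|f\|+\|\nabla f\|,\qquad[g]_h=\|g\|+h^{-1}\|g\|_{(H^1)'} .
\]
On $H^1_0$, the sesquilinear form $\mathfrak a$ of $\lambda/\Theta-\ep^2\cL$ satisfies $|\mathfrak a(v,v)|\geq c\ep^2\|v\|_h^2$ and $|\mathfrak a(v,v')|\leq C\ep^2\|v\|_h\|v'\|_h$. The momentum equation is $\mathfrak a(u,v)=\int p\,\nabla\cdot\bar v$. Let $g=\nabla\cdot u$, and let $p_0$ be the mean of $p$. Taking $v=u-\mathfrak Bg$ and $v=\mathfrak B(p-p_0)$, we get from \eqref{bog}
\begin{equation}\label{low1}
\|u\|_h\leq C[g]_h,\qquad\|p-p_0\|\leq C\ep^2h^{-1}\|u\|_h\leq Ch\|u\|_h .
\end{equation}

For $f\in L^2$ let $Sf=\kappa_\ep\Delta T_f$, where $T_f\in H^1_0$ solves $\lambda T_f/\Theta+f=\kappa_\ep\Delta T_f$. The energy estimate gives $\ep^2\|T_f\|_h\leq Ch\|f\|$, and so $\|Sf\|\leq C\|f\|$. For $\psi\in H^1$ and $\chi=\max(0,1-z/h)$ we have
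\[
\Big|\int\psi\,Sf\Big|\leq\|\chi\psi\|\,\|Sf\|+\kappa_\ep\|\nabla((1-\chi)\psi)\|\,\|\nabla T_f\|\leq Ch^{1/2}\|\psi\|_{H^1}\|f\| .
\]
Thus $[Sf]_h\leq Ch^{-1/2}\|f\|$. By \eqref{eig},
\[
g=g_1-\lambda p_0\Big(\frac1\gamma+\frac{S1}{c_p}\Big),\qquad g_1=S(b\cdot u)-\lambda\Big(\frac1\gamma+\frac S{c_p}\Big)(p-p_0).
\]
By \eqref{small}, $\|b\cdot u\|^2\leq K\|u\|\cdot C\|b\|_{L^3}\|\nabla u\|\leq Cc_0h\|u\|_h^2$. With \eqref{low1} this yields $[g_1]_h\leq Cc_0^{1/2}\|u\|_h$.

It remains to estimate $\lambda p_0$. We have $\int\Theta f\,\overline{Sf}=\int\Theta|Sf|^2+\lambda\kappa_\ep\|\nabla T_f\|^2$. Hence $\Re\int\Theta\,S1\geq0$, and so $\Re\int S1\geq-Cc_0$. For small $c_0$, the identity $\int g=0$ then gives $|\lambda p_0|\leq C|\int g_1|\leq Ch[g_1]_h$. We conclude that $[g]_h\leq Cc_0^{1/2}\|u\|_h$.

For $c_0$ small enough, \eqref{low1} now forces $u=0$. Then $p=p_0$, $\lambda p_0=0$ and $T=0$. So $q$ is constant, and it vanishes because $\langle q\rangle=0$.\qed

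\section{Proof of Proposition~\ref{prop:ac}}\label{sec:ac}

We regard $L_0$ as an operator in $L^2$, whose domain is defined by $p\in H^1$, $\nabla\cdot u\in L^2$ and $u\cdot n=0$. Let $\lambda\notin(-\infty,0]$. In the equation $(\lambda-L_0)U=F$, one first finds $\langle q\rangle$. Then $(p,u)$ solves the acoustic system, which is skew-adjoint and is governed by \eqref{acoustic}. Finally $\vt$ is found algebraically. So the spectrum of $L_0$ outside $(-\infty,0]$ consists of the points $\pm i\omega$, with $\omega$ an acoustic frequency. For $j\leq N$ the eigenvalue $i\omega_j$ is algebraically simple, with projection $\ell_j^0(\cdot)e_j^0$.

\begin{lemma}\label{lem:compact}
Let $\ep_n\to0$, $\beta_n\to\beta$ and $\lambda_n\to\lambda\notin(-\infty,0]$. Let $U_n\in\mathbf V^{-1}$ be bounded in $L^2$, and assume that $(\lambda_n-L_{\ep_n})U_n\to F$ in $L^2$. Then a subsequence of $U_n$ converges in $L^2$ to a solution of $(\lambda-L_0)U=F$.
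\end{lemma}

\begin{proof}
We may assume that $U_n\to U$ weakly. The first equation shows that $\nabla\cdot u_n$ is bounded in $L^2$, so $u\cdot n=0$. Testing the second one with $\bar u_n/\Theta_n$ gives
\begin{equation}\label{un}
\lambda_n\int\frac{|u_n|^2}{\Theta_n}+\ep_n^2\int\big(\mu|\nabla u_n|^2+\mu'|\nabla\cdot u_n|^2\big)=\int p_n\nabla\cdot\bar u_n+\int\frac{F_n^u\cdot\bar u_n}{\Theta_n}.
\end{equation}
Hence $\ep_n\nabla u_n$ is bounded in $L^2$, and $\ep_n^2\cL u_n\to0$ in $H^{-1}$. So $\nabla p_n$ converges in $H^{-1}$, and $p_n$ converges in $L^2$ by the Ne\v{c}as inequality $\|p\|\leq C(\|p\|_{H^{-1}}+\|\nabla p\|_{H^{-1}})$.

The limit satisfies $\lambda u+\Theta\nabla p=F^u$. Thus the right-hand side of \eqref{un} tends to $\lambda\int|u|^2/\Theta$. Multiplying by $\lambda^{-1/2}$ and taking real parts, we find $\limsup\int|u_n|^2/\Theta\leq\int|u|^2/\Theta$. So $u_n\to u$ in $L^2$.

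As in the last equation of \eqref{eig}, $\lambda_nT_n/\Theta_n-\kappa_{\ep_n}\Delta T_n$ now converges in $L^2$. Testing with $\bar T_n$, the same argument gives the convergence of $T_n$.
\end{proof}

\noindent
{\bf Step 1:} spectral projections. By Lemma~\ref{lem:compact}, the eigenvalues of $L_\ep$ in the compact set $\{\Re\lambda\geq0,\ c_0\leq|\lambda|\leq R\}$ can accumulate only at the points $\pm i\omega_j$ as $\ep\to0$. The lemma and the Fredholm alternative also show, by contradiction, that $(\lambda-L_\ep)^{-1}$ is bounded on $L^2$ on a small circle around $i\omega_j$, uniformly in small $\ep$ and in $\beta$. By the lemma again, it converges strongly to $(\lambda-L_0)^{-1}$. So the Riesz projection $\Pi_j^\ep$ and the operator $L_\ep\Pi_j^\ep$ are uniformly bounded, and $\Pi_j^\ep\to\ell_j^0(\cdot)e_j^0$ strongly.

Suppose that $\Pi_j^\ep$ has rank at least two along a sequence $\ep\to0$. Triangularizing $L_\ep$ on its range, we find orthonormal vectors with $L_\ep U=\lambda U$ and $L_\ep V=\lambda'V+cU$, where $c$ is bounded. By the lemma they converge, along a subsequence, to two orthonormal vectors in the generalized eigenspace of $L_0$ for $i\omega_j$. This is impossible. So the rank is one, and the circle contains a single, simple, eigenvalue $\lambda_j$.

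\medskip\noindent
{\bf Step 2:} boundary layer expansion. We follow the method used in \cite{DGLM} for a constant background. We drop the index $j$, and look for formal solutions of \eqref{eig} of the form
\[
\lambda=\sum_{k\geq0}\ep^k\lambda^{k},\qquad(p,u,T)=\sum_{k\geq0}\ep^k\Big[(p^k,u^k,T^k)(x)+(\tilde p^k,\ \tilde v^k+\tilde w^k\nabla z,\ \tilde T^k)(x',z/\ep)\Big].
\]
Here superscripts on the coefficients are indices, $x'$ is the point of $\partial\Omega$ nearest to $x$, and $\tilde v^k$ is tangent to $\partial\Omega$. The profiles decay exponentially in $y=z/\ep$ and are cut off away from the wall. We take $\lambda^0=i\omega$, $(p^0,u^0,T^0/\Theta)$ as in \eqref{e0}, and $\tilde p^0=\tilde w^0=0$. The terms of order $k$ are found from those of lower order as follows.
\begin{itemize}
\item[(a)] The normal momentum equation and the first equation of \eqref{eig} express $\partial_y\tilde p^k$ and $\partial_y\tilde w^k$ through known terms. We integrate from $y=\infty$.
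\item[(b)] The pair $(p^k,u^k)$ solves the inhomogeneous acoustic system with $u^k\cdot n=\tilde w^k|_{y=0}$. This is a Neumann problem for $p^k$ with one solvability condition, which determines $\lambda^k$ (see \eqref{solv}). The last equation of \eqref{eig} then gives $T^k$.
\item[(c)] Let $\mathsf k=(i\omega/\mu\Theta)^{1/2}$, with $\Re\mathsf k>0$. The remaining equations prescribe $(\partial_y^2-\mathsf k^2)\tilde v^k$, and then $(\partial_y^2-s^2\mathsf k^2)\tilde T^k$. We take the decaying solutions that cancel the tangential part of $u^k$, and $T^k$, at the wall.
\end{itemize}

Let us compute $\lambda^1$. At order zero, (c) gives $\tilde v^0=-u^0e^{-\mathsf ky}$ and
\[
(\partial_y^2-s^2\mathsf k^2)\tilde T^0=-s^2\mathsf k^2\,\frac{\Theta\nabla\phi\cdot\nabla\Theta}{\omega^2}\,e^{-\mathsf ky},\qquad\tilde T^0|_{y=0}=-T^0 .
\]
Multiplying by $e^{-s\mathsf ky}$ and integrating, we get
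\[
\partial_y\tilde T^0|_{y=0}=s\mathsf k\Theta\Big(\frac\phi{c_p}-\frac{\nabla\phi\cdot\nabla\Theta}{\omega^2(1+s)}\Big).
\]
In (a) we have $\partial_y\tilde w^1=\frac\kappa{c_p}\partial_y^2\tilde T^0-\operatorname{div}_{\partial\Omega}\tilde v^0$. Since $\kappa/c_p=\mu/s^2$,
\[
\tilde w^1|_{y=0}=\frac{(i\omega\mu\Theta)^{1/2}}s\Big(\frac\phi{c_p}-\frac{\nabla\phi\cdot\nabla\Theta}{\omega^2(1+s)}\Big)-\operatorname{div}_{\partial\Omega}\Big(\frac{(i\omega\mu\Theta)^{1/2}}{\omega^2}\,\Theta\nabla\phi\Big).
\]
In (b) the equations are $i\omega p^1+\gamma\nabla\cdot u^1=-\lambda^1\phi$ and $i\omega u^1+\Theta\nabla p^1=-\lambda^1u^0$. Testing them with $\phi$ and $-i\gamma\nabla\phi/\omega$ and adding, we find
\begin{equation}\label{solv}
2\lambda^1=-\gamma\int_{\partial\Omega}\phi\,\tilde w^1|_{y=0}=-\frac{(i\omega\mu)^{1/2}}{\omega^2}\,D .
\end{equation}
This is the coefficient of $\ep$ in \eqref{expansion}.

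\medskip\noindent
{\bf Step 3:} justification. Given $M$, truncation at a high order gives $\lambda^{\rm app}$ and $U^{\rm app}$ that satisfy the boundary conditions exactly, and \eqref{eig} up to $O(\ep^M)$ in $L^2$. Integrating the continuity equation against $1/\Theta$ shows that $\langle q^{\rm app}\rangle=O(\ep^M)$. So $\|(\lambda^{\rm app}-L_\ep)U^{\rm app}\|=O(\ep^M)$. Set $e^\ep=\Pi^\ep U^{\rm app}$. The resolvent bound of Step 1 gives
\[
\|e^\ep-U^{\rm app}\|=O(\ep^M),\qquad(\lambda^{\rm app}-\lambda)e^\ep=\Pi^\ep(\lambda^{\rm app}-L_\ep)U^{\rm app}=O(\ep^M),
\]
which proves \eqref{expansion}.

The operator \eqref{lame} has ellipticity constant at least $c\ep^2$. Elliptic regularity therefore bounds $\|e^\ep\|_{H^5}$ by a negative power of $\ep$ that does not depend on $M$. The same is true of $U^{\rm app}$. By interpolation, $e^\ep-U^{\rm app}=O(\ep)$ in $C^2(\bar\Omega)$ when $M$ is large.

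It follows that $\cQ_\ep(e_1^\ep,e_1^\ep)$ and $\cQ_\ep(e_2^\ep,\bar e_1^\ep)$ are uniformly bounded on $\Omega$. Indeed, the transport terms are bounded because $u\cdot\nabla z=O(z+\ep)$ near the wall. The pressure gradient is bounded because $\tilde p^0=0$. The dissipative terms contain at most two derivatives and a factor $\ep^2$. These functions converge pointwise, hence in $L^2$, to their values for $\ep=0$. With the strong convergence of $\Pi^\ep_j$, this gives $c_j^\ep\to c_j^0$.\qed

\section{Proof of Proposition~\ref{prop:box}}\label{sec:box}

We corrugate one face of a box, and let the temperature oscillate with the same period as the corrugation. The corrugation plays the role of the stack in a thermoacoustic engine \cite{Swift}.

\medskip\noindent
{\bf Step 1:} the box. Let $Q=(0,\pi)\times\prod_{i=2}^d(0,l_i)$, where the $l_i$ are small and the numbers $1,(\pi/l_i)^2$ are rationally independent. For $\Theta=1$ all acoustic frequencies of $Q$ are simple. The first two are $\sqrt\gamma$ and $2\sqrt\gamma$, with modes $\varphi_j=(2/|Q|)^{1/2}\cos jx_1$. Let $\mathsf F$ be the face $\{x_d=0\}$. For a mode $\varphi$ of frequency $\omega$ we set
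\begin{gather*}
\mathcal D_0(\varphi)=\int_{\partial Q}\Big(\gamma|\nabla\varphi|^2+\frac{\gamma-1}s\omega^2\varphi^2\Big),\qquad
\mathcal D_\beta(\varphi)=\mathcal D_0(\varphi)-\frac\gamma{s(1+s)}\int_{\mathsf F}f_\beta\,\varphi\,\partial_1\varphi,\\
f_\beta(x_1)=\beta_1f_1\sin2x_1+\beta_2f_2\sin4x_1 .
\end{gather*}
The constants $f_1,f_2$ are chosen so that
\begin{equation}\label{box1}
\mathcal D_\beta(\varphi_j)=(1-\beta_j)\,\mathcal D_0(\varphi_j),\qquad j=1,2 .
\end{equation}

Let $\varphi$ be any other mode. The integral over $\mathsf F$ vanishes unless $\varphi$ is the product of some $\varphi_j$, $j\in\{1,2\}$, with a nonconstant function of the other variables. In that case $|\mathcal D_\beta(\varphi)-\mathcal D_0(\varphi)|\leq4\mathcal D_0(\varphi_j)\leq C|\partial Q|/|Q|$ for $\beta_j\in[0,2]$, where $C$ depends only on the gas. On the other hand, $\int_{\partial Q}\varphi^2\geq|\partial Q|/|Q|$ and $\omega^2\geq\gamma\pi^2/\max l_i^2$. We fix the $l_i$ so small that
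\begin{equation}\label{box2}
\mathcal D_\beta(\varphi)\geq\tfrac12\mathcal D_0(\varphi)\qquad\text{for all modes other than }\varphi_1,\varphi_2 .
\end{equation}
We also fix balls with $\mathbb B_0\Subset Q\Subset\mathbb B_1$, and take $c_0,C_0$ from Proposition~\ref{prop:loc}.

\medskip\noindent
{\bf Step 2:} the container and the temperature. Let $\Omega_0\subset Q$ be a smooth convex domain that coincides with $Q$ outside a small neighborhood of the edges. Let $\zeta$ be a smooth function with values in $[0,1]$, whose support meets $\partial\Omega_0$ only in the interior of the flat part $\mathsf F\cap\partial\Omega_0$. We identify the $(x_1,x_d)$-plane with $\C$ through $w=x_1+ix_d$. For small $\alpha,\delta>0$ we define
\begin{gather}
\Omega=\Xi(\Omega_0),\qquad\Xi(x)=x+\delta\alpha\,\zeta(x)\,e^{iw/\delta},\notag\\
\Theta_\beta=1+\beta_3\Re\cos2w-\frac{2\delta}\alpha\Re\big(f_\beta(w)\,e^{iw/\delta}\big).\label{Theta}
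\end{gather}
The function $\Theta_\beta$ is harmonic. The parameters will be chosen in the order $\alpha$, $R$, $\eta_1$, $(\Omega_0,\zeta)$, $\delta$. We always assume $\alpha\leq1/6$.

Let $\mathsf j=1+i\alpha\zeta e^{iw/\delta}$. The matrix $D\Xi$ is multiplication by $\mathsf j$ in the $w$-plane, and the identity in the direction $x_2$ if $d=3$, up to an error $O(\delta)$ whose gradient is $O(1)$. So $\Xi$ is a diffeomorphism, and it turns the normal by $O(\alpha+\delta)$. Hence $\Omega$ is admissible if $\alpha$ is small, depending only on $Q$ and $\mathbb B_0$, and if $\delta$ is small.

On $\Omega$ we have $x_d\geq-\delta$ and
\[
|\Theta_\beta-1|\leq C(\eta_1+\delta/\alpha),\qquad|\nabla\Theta_\beta|\leq C\big(\eta_1+\alpha^{-1}e^{-x_d/\delta}\big).
\]
So \eqref{small} holds with $K=C/\alpha$ once $\eta_1$ and $\delta$ are small. We take $R>\max(C_0K,3\sqrt\gamma)$, different from the frequencies of $Q$. This gives (1). From now on only the finitely many modes below $R$ matter.

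\medskip\noindent
{\bf Step 3:} the limit $\delta\to0$. If $\phi$ solves \eqref{acoustic}, then $\psi=\phi\circ\Xi$ solves
\[
-\gamma\nabla\cdot\big((\Theta_\beta\circ\Xi)\,M\nabla\psi\big)=\omega^2J\psi\ \text{ in }\Omega_0,\qquad M\nabla\psi\cdot n=0\ \text{ on }\partial\Omega_0,
\]
where $J=\det D\Xi$ and $M=J\,D\Xi^{-1}D\Xi^{-T}$. We have $M=M_0+M_1$, with $M_0=\mathrm{Id}$ if $d=2$ and $M_0=\operatorname{diag}(1,|\mathsf j|^2,1)$ if $d=3$, and with $M_1=O(\delta)$ and $\nabla M_1=O(1)$. The coefficients are uniformly elliptic and converge boundedly almost everywhere. So the frequencies converge to those of $(\Omega_0,\Theta^0)$, where $\Theta^0=1+\beta_3\Re\cos2w$, and simple modes converge in $L^2$.

Since $\partial_2|\mathsf j|^2=O(1)$, the divergence of $M$ is bounded. Also $\big||\mathsf j|^2-1\big|\leq\frac12$. Hence
\[
\|\Delta\psi\|\leq(\tfrac12+C\delta)\|\nabla^2\psi\|+C\|\psi\|_{H^1}.
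\]
On the boundary $\partial_n\psi=-M_1\nabla\psi\cdot n$, so $\|\partial_n\psi\|_{H^{1/2}}\leq C\delta\|\psi\|_{H^2}+C\|\psi\|_{H^1}$. On a convex domain, $\|\nabla^2f\|\leq\|\Delta f\|$ when $\partial_nf=0$, see \cite[Chapter 3]{Grisvard}. After lifting the boundary data we conclude that $\psi$ is bounded in $H^2(\Omega_0)$. So the modes converge in $W^{1,4}(\Omega_0)$, and they converge together with their gradients in $L^2(\partial\Omega_0)$.

We can now pass to the limit in \eqref{D}. Where $x_d>0$, the gradient of the last term of \eqref{Theta} tends to zero boundedly. On $\mathsf F\cap\partial\Omega_0$, up to errors $O(\delta)$, the area element is $|\mathsf j|$, and the unit tangential derivatives are $|\mathsf j|^{-1}\partial_1$ and, if $d=3$, $\partial_2$. So the first two terms of \eqref{D} are changed only by a factor $1+O(\alpha)$. For the third one, let $y=x_1/\delta$. Then
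\[
\partial_1(\Theta_\beta\circ\Xi)=\frac2\alpha f_\beta(x_1)\,\partial_yg+O(\eta_1+\delta),\qquad g=-\Re\exp\big(i(y+\alpha\zeta e^{iy})\big),
\]
and $\partial_2(\Theta_\beta\circ\Xi)=O(\delta)$ if $d=3$. The function $\partial_yg=\sin y+O(\alpha)$ has zero mean in $y$, and $|\mathsf j|^{-1}=1+\alpha\zeta\sin y+O(\alpha^2)$. Therefore
\[
\frac2\alpha\cdot\frac1{2\pi}\int_0^{2\pi}|\mathsf j|^{-1}\partial_yg\,dy=\zeta+O(\alpha).
\]
It follows that $\int_{\partial\Omega}\Theta_\beta^{1/2}\phi\nabla\phi\cdot\nabla\Theta_\beta$ converges to
\[
\int_{\mathsf F\cap\partial\Omega_0}\big(\zeta+O(\alpha)\big)f_\beta\,\psi\,\partial_1\psi+O(\eta_1),
\]
where $\psi$ now denotes the limiting mode. The constants in the terms $O(\alpha)$ are absolute.

\medskip\noindent
{\bf Step 4:} proof of (2) and (3). We next let $\Omega_0\to Q$, and $\zeta\to1$ on $\mathsf F$. By convexity the modes stay bounded in $H^2$, so the traces of their gradients are bounded in $L^4$. The frequencies and the integrals above therefore converge to those of $(Q,\Theta^0)$, and the rounded edges do not contribute. For small $\eta_1$, the frequencies of $(Q,\Theta^0)$ below $R$ are simple and its modes are close to those of $(Q,1)$. Consequently, with the order of choices stated in Step 2, the frequencies of $(\Omega,\Theta_\beta)$ below $R$ are simple. Moreover, if $\varphi$ is the $j$-th mode of $Q$, then
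\[
|D_j-\mathcal D_\beta(\varphi)|\leq C\alpha\,\mathcal D_0(\varphi)
\]
uniformly in $\beta$. We have used here that $\int_{\mathsf F}|f_\beta\varphi\,\partial_1\varphi|\leq C\mathcal D_0(\varphi)$. The constant $C$ depends only on $Q$ and on the gas, and not on $R$. We choose $\alpha$ with $C\alpha\leq1/4$. The claims on the signs of the $D_j$ then follow from \eqref{box1} and \eqref{box2}.

For $(Q,\Theta^0)$, the derivative of $\omega_j^2$ at $\beta_3=0$ is $\gamma\int_Q\cos2x_1\cosh2x_d\,|\nabla\varphi_j|^2$. It is negative for $j=1$ and zero for $j=2$. So $\omega_2-2\omega_1$ has the sign of $\beta_3$ at $\beta_3=\pm\eta_1$, and this persists for $(\Omega,\Theta_\beta)$.

\medskip\noindent
{\bf Step 5:} proof of (4). The $p$-component of $\cQ_0(U,U)$ is $-u\cdot\nabla p$, up to a constant on which $\ell_j^0$ vanishes. The $u$-component is $-u\cdot\nabla u-\Theta\vt\nabla p$. If $U$ is a combination of the vectors $e_k^0$ and $\bar e_k^0$, then $u/\Theta$ is a gradient, and an integration by parts gives
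\[
\int(u\cdot\nabla u)\cdot\nabla\phi_j=\int\Big(\frac{\omega_j^2}{2\gamma}\,\frac{u\cdot u}\Theta\,\phi_j+(b\cdot u)(u\cdot\nabla\phi_j)-\frac12(u\cdot u)\,b\cdot\nabla\phi_j\Big).
\]
So $c_1^0$ and $c_2^0$ are integrals of cubic expressions in the modes and their first derivatives. The field $b$ is bounded and tends to zero almost everywhere in the limits above. Hence $c_1^0$ and $c_2^0$ are as close as we wish to their values for $(Q,1)$. There $\vt=p/c_p$, and
\[
2\ell_j^0(\cQ_0(U,U))=\int_Q\varphi_j\Big(-u\cdot\nabla p+\frac{ij\sqrt\gamma}2\Big(u\cdot u+\frac{p^2}{c_p}\Big)\Big).
\]
For $e_k^0$ we have $(p,u_1)=(2/|Q|)^{1/2}(\cos kx_1,\,-i\gamma^{-1/2}\sin kx_1)$. Substituting, we find
\[
c_1^0=c_2^0=i\,\frac{\gamma+1}{4\sqrt\gamma}\Big(\frac2{|Q|}\Big)^{1/2},
\]
which gives (4).\qed

\section{Proof of Proposition~\ref{prop:cm}}\label{sec:cm}

We use the Lyapunov--Perron method (see \cite{VI}), with bounds in a strong norm and contraction in a weaker one. Fix an integer $m\geq6$. Let $\Pi$ be the spectral projection on the four eigenvalues, and set
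\[
\cA=\partial_t-L+\Pi,\qquad\cT_vU=(v\cdot\nabla q,0,0),\qquad\nu=\ep^2(\mu+\mu').
\]
We have $\cN(U)=\cN_1(U)-\cT_uU$. For $k\geq3$ the map $\cN_1$ is smooth from $\mathbf X^k_0$ to $\mathbf Y^k_0$ and vanishes to second order at the origin. The term $\cT_uU$ loses a derivative. We deal with it through the effective viscous flux, in the spirit of the decomposition method of Novotn\'y and Padula \cite{NP}. All constants below are uniform in $\beta$.

\begin{lemma}\label{lem:lin}
For $\sigma\geq0$ small enough and $k\in\{m-1,m\}$ the following holds.
\begin{enumerate}
\item $\cA$ has a bounded inverse from $\mathbf Y^k_\sigma$ to $\mathbf X^k_\sigma$. If $\cA U=F=(F^q,F^u,F^\vt)$, then
\[
\|\Delta q\|_{\cH^k_\sigma}\leq C\|F\|_{\mathbf Y^k_\sigma}+C\|\nu\Delta F^q+\nabla\cdot(F^u/\Theta)\|_{\cH^k_\sigma}.
\]
\item If $v$ is small in $(\cU_0^m)^d$, then $1+\nu(\partial_t+v\cdot\nabla)$ has a bounded inverse on $\cW^k_\sigma$.
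\item $\|v\cdot\nabla q\|_{\cW^k_\sigma}\leq C\|v\|_{\cU^k_0}\big(\|q\|_{\cW^k_\sigma}+\|\Delta q\|_{\cH^k_\sigma}\big)$. The same holds with the indices $0$ and $\sigma$ exchanged on the right-hand side.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We first replace $\cH^k_\sigma$ by $H^k(\R\times\Omega)$, and take the Fourier transform in time. The operator $i\tau-L+\Pi$ is invertible from $\mathbf V^k$ to $\mathbf H^k$ for every $\tau\in\R$. This settles the frequencies $|\tau|\leq\tau_0$.

For $|\tau|\geq\tau_0$ we compare $\cA$ with the diagonal operator
\[
\cA_0U=\big(\partial_tq,\ \partial_tu-\ep^2\Theta\cL u,\ \partial_t\vt-(\gamma-1)\ep^2\kappa\Delta(\Theta\vt)\big).
\]
It has a bounded inverse from $\mathbf Y^k$ to $\mathbf X^k$, by parabolic regularity, and its first component gains a factor $\tau_0^{-1}$. By interpolation, $\|f\|_{\cW^k}\leq C\tau_0^{-1/2}\|f\|_{\cU^k}$ at these frequencies. So $U'=\cA_0^{-1}(\cA_0-\cA)U$ satisfies
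\[
\|q'\|_{\cW^k}\leq C\tau_0^{-1}\|U\|_{\mathbf X^k},\qquad\|(u',\vt')\|_{\cU^k}\leq C\|q\|_{\cW^k}+C\tau_0^{-1/2}\|U\|_{\mathbf X^k}.
\]
For large $\tau_0$ the square of the map $U\mapsto U'$ is a contraction, and so $\cA$ is invertible.

Conjugation by the weight $1/\cosh(\sigma_1(t-t_0))$ changes $\cA$ by an operator of norm $O(\sigma_1)$. For small $\sigma_1$ the inverse is thus bounded in these weighted spaces, uniformly in $t_0$. Taking the supremum over $t_0$ gives the bound in $\mathbf X^k_\sigma$ for $\sigma<\sigma_1$.

Finally, we apply $\nu\Delta$ to the first equation of $\cA U=F$, and add the divergence of the second one divided by $\Theta$. The terms $\nu\Delta\nabla\cdot u$ cancel. Up to terms coming from $\Pi U$, which are smooth in $x$, we get
\[
(1+\nu\partial_t)\Delta q=\nu\Delta F^q+\nabla\cdot(F^u/\Theta)+\nu\Delta(b\cdot u)-\Delta\vt-\partial_t\nabla\cdot(u/\Theta).
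\]
The estimate follows, since $(1+\nu\partial_t)^{-1}$ and $\partial_t(1+\nu\partial_t)^{-1}$ are bounded on $\cH^k_\sigma$.

(2) Since $v=0$ on $\partial\Omega$, the characteristics stay in $\bar\Omega$, and the solution is obtained by integrating along them. The bound is the usual $H^k$ energy estimate for a damped transport equation, applied to the solution and to its gradient with the weight above. There is no boundary term. The commutators are controlled by $\|v\|_{\cH_0^{m+1}}$, and are absorbed by the damping.

(3) The function $v\cdot\nabla q$ vanishes on $\partial\Omega$, and
\[
\Delta(v\cdot\nabla q)=\sum_j\partial_j\big(v_j\Delta q+2\,\partial_jv\cdot\nabla q\big)-(\nabla\cdot v)\Delta q-\Delta v\cdot\nabla q .
\]
If $\Delta_D$ is the Dirichlet Laplacian, then $\Delta_D^{-1}$ and $\Delta_D^{-1}\partial_j$ are bounded from $\cH^k_\sigma$ to $\cW^k_\sigma$. The product estimate concludes the proof.
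\end{proof}

We fix such a $\sigma>0$. In each scale of spaces we write $\|\cdot\|_+$ for the norm with indices $(m,0)$, and $\|\cdot\|_-$ for the norm with indices $(m-1,\sigma)$. Closed balls for $\|\cdot\|_+$ are complete for $\|\cdot\|_-$.

\medskip\noindent
{\bf Step 1:} an approximate inverse of $\cA+\cT_v$. Given $F$ and a small $v$, we define
\[
\chi=\Delta_D^{-1}\nabla\cdot(F^u/\Theta),\qquad q_0=\big(1+\nu(\partial_t+v\cdot\nabla)\big)^{-1}(\chi+\nu F^q),\qquad U_0=(q_0,0,0).
\]
Then $F_1=F-(\cA+\cT_v)U_0$ is equal to
\[
F_1=\big(\nu^{-1}(q_0-\chi)-\langle q_0\rangle,\ F^u-\Theta\nabla q_0,\ F^\vt\big)-\Pi U_0 .
\]
So $F_1$ is a bounded linear function of $(F,q_0)$, and only $\Pi U_0$ contributes to $\nu\Delta F_1^q+\nabla\cdot(F_1^u/\Theta)$. By Lemma~\ref{lem:lin}(1), the first component $q_1$ of $U_1=\cA^{-1}F_1$ has $\Delta q_1$ in $\cH^k_\sigma$. By Lemma~\ref{lem:lin}(3), $\cT_vU_1$ loses no derivative. Setting $\cR_vF=U_0+U_1$ and $\cE_vF=\cT_vU_1$, we obtain
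\begin{equation}\label{param}
(\cA+\cT_v)\cR_vF=F+\cE_vF,\qquad\|\cR_vF\|_+\leq C\|F\|_+,\qquad\|\cE_vF\|_+\leq C\|v\|_+\|F\|_+ .
\end{equation}
If $v$ is replaced by $v'$, the change in $q_0$ solves the transport equation with source $\nu(v-v')\cdot\nabla q_0$. This source is bounded in $\cW^{m-1}_\sigma$ by $C\|v-v'\|_-\|F\|_+$. Hence
\begin{equation}\label{diff}
\begin{aligned}
\|\cR_vF-\cR_{v'}F'\|_-&\leq C\|F-F'\|_-+C\|F\|_+\|v-v'\|_-,\\
\|\cE_vF-\cE_{v'}F'\|_-&\leq C\|v'\|_+\|F-F'\|_-+C\|F\|_+\|v-v'\|_- .
\end{aligned}
\end{equation}

\medskip\noindent
{\bf Step 2:} the damped part. Let $\xi:\R\to\C^2$ satisfy $\|\xi\|_{\cH_0^{m+1}}\leq Cr$. We look for $W$ such that
\begin{equation}\label{W}
\cA W=(\mathrm{Id}-\Pi)\,\cN(U),\qquad U=E\xi+W .
\end{equation}
This means $(\cA+\cT_u)W=G$, where
\[
G=\cN_1(U)-\cT_uE\xi-\Pi\cN(U).
\]
The function $G$ loses no derivative, because $E\xi$ and the range of $\Pi$ are smooth in $x$.

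To a pair $(v,F)$ we associate $W=\cR_vF$, then $U$, its velocity $u$ and $G$, and finally the new pair $(u,\,G-\cE_vF)$. By \eqref{param}, for suitable $C_1,C_2$ and small $r$, this map preserves the set $\{\|v\|_+\leq C_1r,\ \|F\|_+\leq C_2r^2\}$. By \eqref{diff}, its Lipschitz constant for the norm $r\|v\|_-+\|F\|_-$ is $O(r)$. So is its Lipschitz constant with respect to $\xi\in\cH^m_\sigma$. Its fixed point gives a solution $W[\xi]$ of \eqref{W} with
\begin{equation}\label{Wbounds}
\|W[\xi]\|_+\leq Cr^2,\qquad\|W[\xi]-W[\xi']\|_-\leq Cr\|\xi-\xi'\|_{\cH^m_\sigma}.
\end{equation}
The map $\xi\mapsto W[\xi]$ commutes with time translations. Moreover $\Pi W$ is a bounded solution of $\partial_t\Pi W=(L-1)\Pi W$, so $\Pi W=0$.

\medskip\noindent
{\bf Step 3:} the slow part. Let $\chi_1:\C^2\to\C^2$ be smooth, compactly supported and equal to the identity on the unit ball, and let $\chi_r(Z)=r\chi_1(Z/r)$. Given $Z^0\in\C^2$ and $f:\R\to\C^2$ with $\|f\|_+\leq r$, we set
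\[
Z_j(t)=e^{\lambda_jt}Z_j^0+\int_0^te^{\lambda_j(t-t')}f_j(t')\,dt',\qquad\xi=\chi_r(Z),\qquad\hat f_j=\ell_j\big(\cN(E\xi+W[\xi])\big).
\]
On a unit time interval where $\xi$ does not vanish identically, $Z$ is $O(r)$ in $H^{m+1}$. So $\|\xi\|_{\cH_0^{m+1}}\leq Cr$, and $\|\hat f\|_+\leq Cr^2\leq r$. Since $|\Re\lambda_j|\leq\sigma/2$, the map $(Z^0,f)\mapsto\xi$ is Lipschitz from $\C^2\times\cH^{m-1}_\sigma$ to $\cH^m_\sigma$, uniformly in $r$. By \eqref{Wbounds}, the map $f\mapsto\hat f$ has Lipschitz constant $O(r)$ for $\|\cdot\|_-$. So it has a unique fixed point, which is Lipschitz in $Z^0$.

We define $\Gamma(Z^0)=f(0)$ and $\Psi(Z^0)=W[\xi](0)$. These maps are Lipschitz, because $H^{m-1}\subset C^2$ in dimension $d+1$. By uniqueness and translation invariance, $f(t)=\Gamma(Z(t))$ and $W(t)=\Psi(Z(t))$ for all $t$. So $Z$ is the solution of \eqref{reduced} issued from $Z^0$.

If $|Z(t)|\leq r$ for all $t$, then $\xi=Z$. In that case \eqref{reduced} and \eqref{W} add up to $\partial_tU=LU+\cN(U)$. Finally $\Gamma_j(Z)=\ell_j(\cN(EZ+\Psi(Z)))$ for $|Z|\leq r$, and $\Psi=O(r^2)$ in $C^2(\bar\Omega)$. This gives the estimate on $\Gamma$.\qed

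\section{Proof of Theorem~\ref{th:main}}\label{sec:main}

Let $a$, $M_*$ and $\eta_*$ be given by Lemma~\ref{lem:horseshoe}. We take $\Omega$ and the family $\Theta_\beta$ from Proposition~\ref{prop:box}, after decreasing $\eta$ if necessary. By Proposition~\ref{prop:ac} there is $\ep_0>0$ such that, for $\ep<\ep_0$, the following holds on $\cP$.
\begin{itemize}
\item The assumptions of Proposition~\ref{prop:cm} are satisfied.
\item $|\lambda_j-ij\sqrt\gamma|\leq1/10$ for $j=1,2$.
\item The numbers $c_j=c_j^\ep$ do not vanish, and $\big|c_1c_2/|c_1c_2|+1\big|\leq\eta_*/(2M_*^2)$.
\item The $j$-th component of the continuous map
\[
\beta\longmapsto\big(\Re\lambda_1,\ \Re\lambda_2,\ \Im(\lambda_2-2\lambda_1)\big)
\]
is negative on the face of $\cP$ where $\beta_j$ is minimal, and positive on the opposite face.
\end{itemize}
Fix such an $\ep$. By the Poincar\'e--Miranda theorem, the image of the last map contains a neighborhood of $0$. So for every small $\varrho>0$ we can choose $\beta\in\cP$ and $\omega\in\R$ such that
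\[
\lambda_1=i\omega+\varrho(-1-ia^2),\qquad\lambda_2=2i\omega+\varrho a .
\]
We apply Proposition~\ref{prop:cm} with $r$ equal to a large fixed multiple of $\varrho$.

Consider the quadratic monomials in \eqref{reduced}. For the frequencies $\omega$ and $2\omega$, the only resonant ones are $Z_2\bar Z_1$ in the first equation and $Z_1^2$ in the second. By \eqref{cj} their coefficients are $c_1$ and $c_2$. All the others are removed by a quadratic change of variables $Z'=Z+O(|Z|^2)$, whose coefficients are bounded uniformly in $\varrho$. We then set
\[
Z_1'(t)=\varrho\,|c_1c_2|^{-1/2}A_1(\varrho t),\qquad Z_2'(t)=\varrho\,c_1^{-1}A_2(\varrho t),\qquad\varpi=\omega/\varrho .
\]
On the ball $\{|A|\leq M_*\}$ this gives
\begin{align*}
A_1'&=(i\varpi-1-ia^2)A_1+A_2\bar A_1+O(\varrho),\\
A_2'&=(2i\varpi+a)A_2+\frac{c_1c_2}{|c_1c_2|}A_1^2+O(\varrho),
\end{align*}
where the remainders are Lipschitz functions of $A$. For small $\varrho$, Lemma~\ref{lem:horseshoe} applies, and provides a compact invariant set for \eqref{reduced}.

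The map $Z\mapsto EZ+\Psi(Z)$ is continuous, and it is injective because $\ell_j(EZ+\Psi(Z))=Z_j$. It sends the orbits of this invariant set to bounded solutions of \eqref{sys} defined on $\R$. As noted in Section~\ref{sec:slowfast}, these solve \eqref{NSF}--\eqref{BC} with $\theta_B=\Theta_\beta|_{\partial\Omega}$, and they have the mass of \eqref{rest}. We take for $\cK$ the image of the invariant set, written in the variables $(\rho,u,\theta)$.\qed

\appendix
\section{A horseshoe for the amplitude equations}\label{app}

The asymptotic reduction of \eqref{model} to a map of the line, for weak growth of the second mode, is due to Hughes and Proctor \cite{HP}. We need a rigorous version that is stable under $C^0$ perturbations. The covering argument at the end of the proof is the one of topological horseshoes \cite{KY}.

\begin{lemma}\label{lem:horseshoe}
There are $a,M_*,\eta_*>0$ with the following property. Let $\varpi\in\R$, and let $G:\{|A|\leq M_*\}\to\C^2$ be Lipschitz with $\sup|G|\leq\eta_*$. Then the system
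\begin{align*}
A_1'&=(i\varpi-1-ia^2)A_1+A_2\bar A_1+G_1(A),\\
A_2'&=(2i\varpi+a)A_2-A_1^2+G_2(A)
\end{align*}
has a compact invariant set with a compact global cross-section, whose return map has the golden mean shift as a factor.
\end{lemma}

\begin{proof}
For $A_1\neq0$ let $I=|A_1|^2$ and $A_2\bar A_1/A_1=X+i(Y+a^2)$. Assume first that $G=0$. Then, for every $\varpi$,
\begin{equation}\label{IXY}
I'=2(X-1)I,\qquad X'=aX-I+2Y(Y+a^2),\qquad Y'=(a-2X)Y+a^3 .
\end{equation}
In particular
\begin{equation}\label{aux}
(IY)'=(a-2)IY+a^3I,\qquad(|A_2|^2)'=2a|A_2|^2-2XI,\qquad(|A|^2)'\leq2a|A|^2 .
\end{equation}
So solutions stay bounded over times $O(1/a)$, and $Y>0$ for $t>0$ if $Y(0)\geq0$. Let
\[
J_0=[1.5,\,1.9],\qquad J_1=[2.1,\,2.7],\qquad\Sigma_i=\{A:\ I=a^2,\ X\in J_i,\ 0\leq Y\leq a\}.
\]
We follow a solution that starts in $\Sigma_0\cup\Sigma_1$ with $X=X_0$, and we set $X_*=|2-X_0|\in[0.1,0.7]$. All estimates are uniform in the initial point as $a\to0$.

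\medskip\noindent
{\bf Step 1:} the burst. By \eqref{aux} we have $IY\leq Ca^3$. So $Y\leq Ca$ as long as $I\geq a^2$, and then $X'=-I+O(a)$. It follows that $(I+(X-1)^2)'=O(a)$. Over times at most $a^{-1/2}$ we therefore have
\[
I+(X-1)^2=(X_0-1)^2+o(1)\geq\tfrac15 .
\]
In particular $|X-1|\geq0.3$ when $I\leq1/10$, and $X'\leq-1/20$ when $I\geq1/10$. Hence $I$ grows exponentially up to $1/10$, stays above this level for a bounded time, and then decays exponentially. It comes back to $a^2$ after a time $O(\log\frac1a)$. At that moment $X=2-X_0+o(1)$ and $|A_2|=X_*+o(1)$.

\medskip\noindent
{\bf Step 2:} the slow growth. We reset the time to zero. As long as $I\leq a^2$ and $t=O(1/a)$, \eqref{aux} gives $|A_2|=X_*e^{at}+o(1)$.

While $X\leq-X_*/2$ we have $Y'\geq X_*Y+a^3$, so this lasts at most $O(\log\frac1a)$. Whenever $|X|\leq X_*/2$ we have $Y\geq X_*/2$, and so $X'\geq X_*^2/4$. Thus $X$ enters the region $X\geq X_*/2$ and stays there. In that region $Y'\leq-X_*Y/2+a^3$. So after a time $O(\log\frac1a)$ we have $Y=O(a^3)$ and $X=X_*e^{at}+o(1)$. By \eqref{IXY},
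\[
\frac a2\log\frac I{a^2}=X_*(e^{at}-1)-at+o(1),
\]
and $I$ decreases as long as $|A_2|<1$. Consequently $I$ first returns to the value $a^2$ at a point where
\begin{equation}\label{return}
X=\Phi(X_0)+o(1),\qquad0<Y<a .
\end{equation}
Here $\Phi=\Phi(X_0)>1$ is defined by $\Phi-\log\Phi=X_*-\log X_*$. The function $x-\log x$ takes at $0.7,\ 1.5,\ 0.5,\ 2,\ 3,\ 0.1$ the increasing values $1.05\ldots$, $1.09\ldots$, $1.19\ldots$, $1.30\ldots$, $1.90\ldots$, $2.40\ldots$ Hence
\begin{equation}\label{cover}
\Phi(1.5)<2,\qquad\Phi(1.9)=\Phi(2.1)>3,\qquad\Phi(2.7)<1.5 .
\end{equation}

\medskip\noindent
{\bf Step 3:} conclusion. We fix $a$ so small that the error in \eqref{return} does not affect the strict inequalities \eqref{cover}. The orbit segments considered above fill a compact subset of $\{I>0,\ |A|<M_*\}$, for some $M_*$. They meet $\{I=a^2\}$ transversally, since $X\neq1$ at the crossings. Near this set, a perturbation $G$ changes the right-hand sides of \eqref{IXY} by $O(\eta_*)$, uniformly in $\varpi$. By Gr\"onwall's lemma, for small $\eta_*$ the first return map $P$ to $\{I=a^2,\ X>1\}$ is still defined, continuous and injective on $\Sigma_0\cup\Sigma_1$. It takes its values in $\{0<Y<a\}$, and its $X$-component satisfies the inequalities \eqref{cover} on the faces $X\in\partial J_i$.

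Say that a path crosses $\Sigma_i$ if it lies in $\Sigma_i$ and joins these two faces. If $(i,j)\neq(0,0)$, the image under $P$ of a path crossing $\Sigma_i$ contains a path crossing $\Sigma_j$. By induction, every finite word without two consecutive zeros is the itinerary of some point. By compactness the same holds for bi-infinite sequences.

The points that have such a bi-infinite itinerary form a compact set on which $P$ is a homeomorphism. The itinerary is a continuous surjection from this set onto the golden mean shift, and it intertwines $P$ with the shift. The return time is continuous and positive, so the orbits through these points form the required compact invariant set.
\end{proof}

\end{document}
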